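\documentclass[10pt,twoside]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\SL}{\widetilde{SL_2}}
\newcommand{\step}[2]{\medskip {\bf step #1}: #2

}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}{$\diamondsuit$ \medskip}

\begin{document}

\begin{center}
\Large{Zero-entropy isometries of smooth compact Lorentz manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
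\end{center}

\begin{quotation}
\small{We determine the structure of the non-equicontinuous isometries of zero entropy of compact $C^\infty$ Lorentz manifolds, in all dimensions and with no assumption of analyticity. Either the isometry comes from a horocycle flow, or every one of its orbits comes from a unipotent affine map of a nilmanifold. In the second case a Heisenberg group acts locally on a dense open set, which need not be the whole manifold. As a consequence, the derivatives of the iterates of any Lorentz isometry are bounded, grow quadratically, or grow exponentially.}
\end{quotation}

\section{Introduction}

An isometry of a compact manifold is \emph{equicontinuous} if its powers lie in a compact group of isometries. On a Lorentz manifold, all other isometries have invariant foliations.

\begin{thm}[Zeghib \cite{Ze3}, Theorem 1.1]
\label{zeghib}
Let $f$ be a non-equicontinuous isometry of a compact connected Lorentz manifold. As $n\to\pm\infty$, the direction most contracted by $D_xf^n$ converges, uniformly in $x$, to an $f$-invariant Lipschitz field $N^\pm$ of lightlike lines. Each of $(N^\pm)^\perp$ is tangent to a foliation with totally geodesic leaves. The topological entropy of $f$ vanishes if and only if $N^+=N^-$.
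\end{thm}

Zeghib asks in \cite{Ze3} for the basic patterns from which all Lorentz isometries are built. Two patterns of zero entropy are familiar. One is the horocycle flow on a compact quotient of $PSL_2(\R)$. The other is a unipotent affine map of a nilmanifold, such as a translation by a noncentral element of a Heisenberg group. Lyapunov exponents do not distinguish either of them from a rotation.

The published answers require a large group, a small dimension, or a special metric. Connected isometry groups were classified by Adams and Stuck \cite{AS} and by Zeghib \cite{Ze1}, \cite{Ze2}. The manifolds are understood when the group contains $SL_2(\R)$ locally (Gromov \cite{Gr}) or a warped Heisenberg group \cite{Ze1}. Melnick \cite{Me} classified the real-analytic Heisenberg actions of codimension one. Zeghib \cite{Ze4} studied analytic metrics with many lightlike geodesic hypersurfaces, Frances \cite{Fr2} groups of exponential growth, and Piccione and Zeghib \cite{PZ} manifolds with a somewhere timelike Killing field. Flows of parallel lightlike fields are studied in \cite{MZ} and \cite{HKMZ}. The closest earlier results are in dimension three, where Zeghib \cite{Ze5} classified isometric flows and Frances \cite{Fr1} classified all smooth closed manifolds with noncompact isometry group.

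This paper treats a single isometry of zero entropy, for smooth metrics in every dimension. The main difficulty is that local Killing fields of a smooth metric need not extend, and Section 3 shows that they really can fail to do so.

\medskip
{\bf Statement of Results. } Let $M$ be a compact connected $C^\infty$ Lorentz manifold, with universal cover $\tM$ and fundamental group $\Gamma$. After passing to a double cover and squaring, we may assume that $M$ is time-oriented and that $f$ preserves the time orientation. When the entropy vanishes, write $N=N^\pm$, and let $\F$ be the foliation tangent to $N^\perp$. Denote by $H_m$ the Heisenberg group of dimension $2m+1$, and by $g_0$ the Killing metric on the universal cover $\SL$ of $SL_2(\R)$.

\begin{thm}[Classification]
\label{main}
Let $f$ be a non-equicontinuous isometry of $M$ with zero topological entropy. Then $N$ and $\F$ are $C^\infty$, and $N$ is spanned on $\tM$ by a complete Killing field $Z$. Exactly one of the following holds.

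\smallskip
{\bf Horocyclic type.} The universal cover is $\SL\times B$, the field $Z$ is a left-invariant lightlike field on $\SL$, and the metric is
\begin{equation}
\label{horo}
w\,g_0+h\,\alpha_0^2+2\,\alpha_0\,\mu+g_B,\qquad \alpha_0=g_0(Z,\cdot).
\end{equation}
Here $(B,g_B)$ is a complete Riemannian manifold, $w>0$ and $h$ are functions on $B$, and $\mu$ is a $1$-form on $B$. The field $Z$ descends to $M$, and $f=e^{tZ}\circ k$, where $t\neq0$ and $k$ is an equicontinuous isometry commuting with $Z$.

\smallskip
{\bf Nil type.}
\begin{enumerate}
\item[(a)] The group $e^{\R Z}$ is precompact modulo $\Gamma$ in $\mathrm{Isom}(\tM)$.
\item[(b)] For every $x\in M$ there are a compact nilmanifold $X$, a unipotent affine map $A$ of $X$, an integer $m\geq1$, and a smooth map $\pi:X\to M$ such that $x\in\pi(X)$ and $\pi\circ A=f^m\circ\pi$.
\item[(c)] The foliation $\F$ has an $f$-invariant transverse affine structure, with developing map locally bi-Lipschitz on transversals.
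\item[(d)] There is a dense open invariant union of leaves $\Omega$ such that the universal cover of each of its components has a locally faithful isometric action of some $H_m\times\R^l$, $m\geq1$. This action preserves each leaf, the center of $H_m$ is generated by $Z$, and every point has a stabilizer with nontrivial unipotent derivative.
\end{enumerate}
\end{thm}

\begin{thm}[Growth]
\label{growth}
For any isometry $f$ of a compact connected $C^\infty$ Lorentz manifold, exactly one of the following holds.
\begin{enumerate}
\item The derivatives $Df^n$ are uniformly bounded.
\item There is $C$ such that $C^{-1}n^2\leq\|D_xf^n\|\leq Cn^2$ for all $x$ and all $n\geq1$.
\item The entropy of $f$ is positive, and $\max_x\|D_xf^n\|$ grows exponentially.
\end{enumerate}
\end{thm}

We do not describe the geometry in positive entropy, nor decide which of the metrics (\ref{horo}) have compact quotients. We also do not know whether the developing map in (c) is smooth.

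Killing generators, and the use of recurrence to produce isotropy, come from Nomizu \cite{No}, Gromov \cite{Gr} and D'Ambra \cite{DA}. Frances \cite{Fr1} showed how to exploit them for smooth metrics. We use a version of these generators that is global along the leaves of $\F$. Lemma \ref{hull} is the argument of Zassenhaus and Auslander. Lemma \ref{marked} is akin to the warped product rigidity of He, Petersen and Wylie \cite{HPW}, and step 1 of Theorem \ref{horothm} is in the spirit of Carri\`ere's discompactness \cite{Ca}.

\section{Definitions}

From now on $M$ and $f$ are as in Theorem \ref{main}, and $d=\dim M$. \emph{Leaves} are leaves of $\F$, and a \emph{saturated} set is a union of leaves. The isometry group of a connected Lorentz manifold acts freely and properly on its frame bundle, and $f$ generates a discrete subgroup of $\mathrm{Isom}(M)$. Since $f$ preserves the finite volume of $M$, each component of an invariant open set is preserved by a power of $f$. We write
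$$R(X,Y,X',Y')=\la R(X,Y)X',Y'\ra,\qquad X\wedge Y=\la X,\cdot\ra Y-\la Y,\cdot\ra X .$$

\subsection{The shear}

Let $Q=N^\perp/N$, a Euclidean bundle. Along each leaf, $N$ and $Q$ inherit connections. The letter $v$ will denote a section of $N$ parallel along the path under discussion.

Fix a smooth future timelike field $T$. Let $V\in N$ satisfy $\la V,T\ra=-1$, and let $W$ be the lightlike field in the span of $V$ and $T$ with $\la V,W\ra=1$. Identify $Q$ with the \emph{screen} $\{V,W\}^\perp$. Let $|\cdot|$ be the Riemannian norm for which $V$ and $W$ are orthonormal and orthogonal to the screen. A \emph{null rotation} is an endomorphism $V\wedge e$ with $e\in Q$. Put $\alpha=\la V,\cdot\ra$. Since the leaves are totally geodesic, almost everywhere
$$\nabla V=\theta\otimes V+\alpha\otimes j,\qquad \nabla W=-\theta\otimes W+\omega,$$
where $\theta$, $j$ and $\omega$ are bounded, and $j$ and $\omega$ take values in $Q$. The section $j$ depends only on $N$. Put $\eta=\la j,\cdot\ra$ and $\tau=\omega(V)$.

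Define $\lambda_n>0$ by $Df^n(V)=\lambda_nV$, and the \emph{shear} $b_n\in Q$ by
$$W_n:=\lambda_n^{-1}(f^n)^*W=W+b_n-\tfrac12|b_n|^2V .$$
Then
\begin{equation}
\label{cocycle}
b_{n+m}=b_n+\lambda_n^{-1}(f^n)^*b_m,\qquad |b_{-n}|\circ f^n=\lambda_n|b_n| .
\end{equation}
Put $\omega_n=\lambda_n^{-1}(f^n)^*\omega$. Differentiating $W_n$ and projecting to the screen gives
\begin{equation}
\label{db}
\nabla b_n+\theta\, b_n+\alpha\left(\eta(b_n)b_n-\tfrac12|b_n|^2j\right)=\omega_n-\omega .
\end{equation}
If $X=\alpha(X)W_n+X'$, and $\|X'\|$ is the norm of the class of $X'$ in $Q$, then
\begin{equation}
\label{omegan}
\omega_n(X)=\la X,W_n\ra\,(f^n)^*\tau+O\left(\lambda_n^{-1}\|X'\|+\lambda_n^{-2}|\alpha(X)|\right).
\end{equation}
The \emph{weight} of a component of a covariant tensor is the number of its arguments equal to $V$ minus the number equal to $W$, the others being in the screen.

\begin{lmm}
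\label{basic}
(a) As $|n|\to\infty$, both $|b_n|$ and $\lambda_n|b_n|$ tend to infinity uniformly.

(b) The components of positive weight of every $\nabla^mR$ vanish.

(c) Let $A$ be measurable. For almost every $x\in A$ there are $n_k\to\infty$ with $f^{n_k}x\in A$ and $\log\lambda_{n_k}(x)$ bounded.

(d) No measurable line field transverse to $N^\perp$, defined on a set of positive measure, is $f$-invariant.
\end{lmm}

\begin{Pf}
The singular values of $D_xf^n$ are $\Lambda,1,\ldots,1,\Lambda^{-1}$, where $\Lambda\to\infty$ uniformly, by properness. By Theorem \ref{zeghib} the line of $W_n$ tends to $N$, which with (\ref{cocycle}) gives (a). In a frame of singular vectors, a component of weight $m>0$ of a bounded invariant tensor is $O(\Lambda^{-m})$, which gives (b).

The Lyapunov exponents vanish almost everywhere by Pesin's formula, so $\log\lambda_1$ has mean zero on almost every ergodic component. Then (c) is Atkinson's theorem \cite{At}: the Birkhoff sums of an integrable function of mean zero return infinitely often near zero along the visits to any set of positive measure. A line field as in (d) determines an invariant lightlike line different from $N$. By (c), $b_n(x)$ would then be bounded along a subsequence, contradicting (a).
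\end{Pf}

The components $S(Y,Y')=R(W,Y,V,Y')$, for $Y,Y'\in Q$, and $s=R(W,V,V,W)$ have weight zero, so they depend only on $N$. If $N$ is differentiable along a transversal at one point, it is so along the whole leaf, because leaves are totally geodesic. This holds for almost every leaf, and $j$ is smooth on such a leaf. Let $\sigma$ be a path in it, and let $\phi=\la X,v\ra$, where $X$ is a transverse vector carried along $\sigma$ by the linear holonomy. Computing $R(W,\sigma')V$ and $d\alpha=(\theta-\eta)\wedge\alpha$ gives
\begin{equation}
\label{riccati}
j'=\eta(\sigma')j-S(\sigma',\cdot),\qquad \phi'=-\eta(\sigma')\phi .
\end{equation}

\begin{propn}
\label{complete}
A path $\sigma:[0,\ell)\to L$ in a leaf, whose velocity is bounded in a parallel frame, has an endpoint in $L$.
\end{propn}

\begin{Pf}
Take a parallel frame with lightlike vectors $v$ and $w$, where $\la v,w\ra=1$. Write $W_n/|v|=w+y_n-\frac12|y_n|^2v$. Then $y_n-y_0=b_n/|v|$, and by (\ref{omegan})
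\begin{equation}
\label{yn}
|y_n'|\leq C\left(|\la\sigma',w+y_n\ra|+\frac{\|\sigma'\|}{\lambda_n|v|}\right).
\end{equation}
For large $n$, both $1/|v|$ and $1/(\lambda_n|v|)$ are at most $|y_n-y_0|$, by Lemma \ref{basic}(a). Gronwall's inequality for the pair $(y_0,y_n)$ shows that $y_0$ is bounded. Then $|y_n'|\leq C(1+|y_n|)$ with $C$ independent of $n$, while $|y_n(0)|\to\infty$. So for some $n$ we have $|y_n-y_0|\geq1$ on $[0,\ell)$, and therefore $|v|\leq\max|b_n|$. As $v$ and $y_0$ are bounded, so is $|\sigma'|$.
\end{Pf}

Thus the leaves are geodesically complete. Also, for a Killing field on the universal cover of a saturated open set, \emph{every orbit contained in a leaf is complete}: in a parallel frame, the velocity of an orbit solves a linear equation with constant coefficients.

Along an \emph{$N$-geodesic}, meaning one with $\sigma'=v$, inequality (\ref{yn}) says that $|y_n'|\leq C$. Thus $|b_n|/|v|$ is $2C$-Lipschitz for all $n$, and Lemma \ref{basic}(a) gives
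\begin{equation}
\label{sublinear}
1/|v(t)|=o(t).
\end{equation}

Since $\mathrm{div}\,V=\theta(V)$, the conditional measures of the volume on $N$-geodesics are given by the affine parameter. They are infinite in both directions, so the flow of $V$ is conservative. The Hurewicz ratio ergodic theorem (see \cite{Kr}) therefore gives the following \emph{averaging principle}. Over a union of $N$-geodesics, a bounded function has the same integral as the limit of its affine averages along long segments of $N$-geodesics.

\subsection{Nilpotent hulls}

\begin{lmm}
\label{hull}
Let $\Delta$ be a discrete subgroup of a Lie group $G$. Let $\fh$ be an $\mathrm{Ad}\,G$-invariant ideal such that $\fz=[\fh,\fh]$ is central in $\fh$. There is a connected nilpotent subgroup $P$, in which $\Delta\cap P$ is a cocompact lattice, with the following property. If $\delta_k\in\Delta$ and $X_k\in\fh$, if $\delta_ke^{X_k}$ is bounded, and if $X_k\to\infty$ in $\fh/\fz$, then every limit direction of $X_k$ in $\fh/\fz$ comes from $\fp+\fz$.
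\end{lmm}

\begin{Pf}
Split the Lie algebra into $\fz$, a complement of $\fz$ in $\fh$, and a complement of $\fh$. Multiply fixed norms on these by $\epsilon^2$, $\epsilon$ and $1$. The resulting norms satisfy $\|[X,Y]\|_\epsilon\leq C\|X\|_\epsilon\|Y\|_\epsilon$, with $C$ independent of $\epsilon\leq1$.

Fix $\rho$ small compared with $1/C$. Let $F$ be the set of Campbell--Hausdorff logarithms of the products $e^Ye^X\in\Delta$ with $\|Y\|_1<\rho$ and $X\in\fh$. Any finite $F_1\subset F$ lies in the ball of radius $2\rho$ for some $\epsilon$. Let $F_{i+1}$ consist of the logarithms of the commutators of $e^{F_1}$ with $e^{F_i}$. These sets shrink to $0$, so they equal $\{0\}$ eventually, by discreteness. Let $\fp_i$ be the subalgebra generated by the $F_l$ with $l\geq i$. By descending induction, $e^{\mathrm{ad}\,Y}$, and hence $Y$, acts trivially on $\fp_i/\fp_{i+1}$ for each $Y\in F_1$. So $F$ generates a nilpotent algebra $\fp$. In the corresponding connected group $P$, the subgroup $\Delta\cap P$ is cocompact by Malcev's theory (\cite{Ra}, Chapter 2).

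Pass to a subsequence along which $\delta_ke^{X_k}$ and the direction of $X_k$ converge. Then $\delta_k^{-1}\delta_l=e^{X_k}e^{Y}e^{-X_l}$, with $Y\to0$ as $k,l\to\infty$. For large fixed $k$ and $l\to\infty$, the logarithm of this element is in $F$, and modulo $\fz$ it equals $-(1+O(\|Y\|_1))X_l+O(1)$. Divide by the norm of $X_l$, and let $l$ and then $k$ tend to infinity.
\end{Pf}

\section{Construction of examples}

{\bf Example.} Horocyclic type.

Let $B$ be any compact Riemannian manifold, with any $w>0$, $h$ and $\mu$. Then (\ref{horo}) is a Lorentz metric, invariant under left translations and under the flow of $Z$. It descends to $(\Gamma_0\backslash\SL)\times B$ for each cocompact lattice $\Gamma_0$, where $Z$ generates a horocycle flow.

\medskip
{\bf Example.} Nil type without a global Heisenberg algebra.

Let $\chi_1$ and $\chi_2$ be nonzero smooth functions on $\R/\Z$, supported in disjoint closed intervals $I_1,I_2\subset(0,1)$. Let $a$ be a smooth periodic function with $a=0$ near $I_1$ and $a(u)=u$ near $I_2$. On $\R^4/\Z^4$ take the metric
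$$2\,du\,dv+dx^2+(dy-a'(u)dx)^2+F\,du^2,$$
where $F=\chi_1(u)\cos2\pi y+\chi_2(u)\cos2\pi(y-x)$. The map
$$f(u,v,x,y)=(u,\ v-2x-2u,\ x+2u,\ y+2a(u))$$
is a non-equicontinuous isometry of zero entropy, and $Z=\partial_v$.

At a point with $u_0\in I_1$ and $F_{yyy}\neq0$, the only null rotations that preserve $\nabla R$ are the multiples of $\partial_v\wedge\partial_x$. The local Killing field that vanishes there with this derivative is
$$Y=(u-u_0)\partial_x+a(u)\partial_y-(x-x_0)\partial_v ,$$
and $Y$ is Killing wherever $Y(F)=0$. A Killing field that commutes with $Z$ and is tangent to the leaves preserves the second leafwise derivatives of $F$. It must therefore annihilate $y-x$ over the support of $\chi_2$. But $Y(y-x)=u_0\neq0$ there, so $Y$ does not extend to $\tM$. Hence one cannot take $\Omega=M$ in Theorem \ref{main}(d).

\medskip
{\bf Example.} Nil type where $Z$ does not descend.

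Let $\R$ act on $\R^{1,2}$ by a rational one-parameter group of null rotations, and put $G_0=\R^3\rtimes\R$. Let $G=(G_0\times G_0)\rtimes\R$, where the last factor scales the two copies of $\R^3$ by $e^t$ and $e^{-t}$. Through the two embeddings of $\mathcal{O}=\Z[\sqrt2]$, the group $(\mathcal{O}^3\rtimes m\mathcal{O})\rtimes\la3+2\sqrt2\ra$ is a cocompact lattice $\Gamma$ of $G$, for a suitable integer $m$. Take a left-invariant metric which is the Lorentz form on the first $\R^3$ and is positive definite on the sum of the other factors, the two being orthogonal. Right translation by the factor $\R$ of the first $G_0$ is an isometric flow of zero entropy on $\Gamma\backslash G$. The unit $3+2\sqrt2$ rescales $Z$.

\section{Killing generators along the leaves}

\subsection{Existence of null rotations}

The $1$-jets $(X,\nabla X)$ of Killing fields are the parallel sections of $TM\oplus\mathfrak{so}(TM)$ for the connection
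$$D_Y(X,B)=(\nabla_YX-BY,\ \nabla_YB-R(Y,X)).$$
A \emph{Killing generator} is a pair $(X,B)$ with $\nabla_X\nabla^mR=B\cdot\nabla^mR$ for all $m\geq0$. We call $X$ its \emph{value}. The following facts are standard (see \cite{No}). The generators at a point form a Lie algebra under
$$[(X,B),(X',B')]=(B'X-BX',\ [B',B]+R(X,X')).$$
They are annihilated by the curvature of $D$. The derivative of a family of generators is again a generator, and $D$ is a derivation of their bracket.

Let $\mathcal{A}$ be the bundle of pairs $(\psi V,V\wedge e)$. By Lemma \ref{basic}(b) it is parallel along leaves, and $(\psi v,v\wedge e)$ is parallel along $\sigma$ if and only if
\begin{equation}
\label{transport}
\psi'=-\la e,\sigma'\ra,\qquad e'=-\psi\,S(\cdot,\sigma').
\end{equation}

Let $\fk_x$ be the algebra of generators at $x$ whose transport along \emph{every path in the leaf} of $x$ consists of generators. We view its elements as parallel sections over the universal cover of the leaf. Let $\fb\subset\fk$ consist of those whose values are tangent to the leaf, and put $\fa=\fk\cap\mathcal{A}$. Then
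\begin{equation}
\label{filtration}
[\fk,\fa]\subset\fb,\qquad[\fb,\fa]\subset\fa,\qquad[\fa,\fa]=0 .
\end{equation}
Finally, let $E_x=\{e\in Q_x:(0,V\wedge e)\in\fa_x\}$ and $r(x)=\dim E_x$.

It suffices to test membership in $\fk$ along broken geodesics. So $\fk_x$ and $\fa_x$ are defined by linear equations depending smoothly on $(x,N_x)$, and they are closed under limits. Their dimensions are upper semicontinuous and constant on leaves.

Let $\gamma$ be a smooth transversal, and let $I$ be a compact set of parameters on which both dimensions are constant. Over $I$, both $\fk$ and $\fa$ have bases which are \emph{regular}, that is, restrictions of smooth functions of $(t,N_{\gamma(t)})$. A regular section $X$ of $\fk$ is Lipschitz, so $\dot X=D_tX$, taken along $I$, exists almost everywhere.

We claim that $\dot X\in\fk$. Transport $X(t)$ along a family of broken geodesics in the nearby leaves. This gives a family of generators. Its $t$-derivative is a generator, and it is parallel along the broken geodesic because the curvature of $D$ annihilates generators. This proves the claim.

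Let $\Omega$ be the set where the dimensions of $\fk$ and $\fa$ are locally constant. It is dense, open, saturated and invariant. By the claim, $\fk$ is a local system of Killing fields on $\Omega$.

Consider the frames $(v,e_1,\ldots,e_{d-2},w)$ over a leaf, with $v\in N$, with $w$ lightlike, $\la v,w\ra=1$, and with $(e_i)$ an orthonormal basis of $\{v,w\}^\perp$. The vector group $\R\times\R^{d-2}$ acts on them: $(\psi,e)$ moves a frame parallel along the $N$-geodesic for time $\psi$ and applies $\exp(v\wedge e)$. A frame identifies this group with $\mathcal{A}$. Differentiation along the action raises the weight. So the components of the $\nabla^mR$ are polynomial on each orbit, and $S$ is constant on it.

For $a\in\R^{d-2}$, let $H_a$ be the vector field which moves a frame parallel along the geodesic with velocity $\sum a_ie_i$. It is complete by Proposition \ref{complete}. Its brackets with the generators of the action are combinations of these generators, with coefficients that are constants or components of $S$. Hence \emph{the flow of $H_a$ maps orbits to orbits affinely, with linear part the transport} (\ref{transport}).

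\begin{lmm}
\label{poly}
If $\log\lambda_{n_k}(x)$ is bounded, then $b_{n_k}(x)$ stays at bounded distance from $E_x$. Moreover, $E_x\neq0$ for every $x\in M$.
\end{lmm}

\begin{Pf}
Let $p$ be a frame at $x$ with $v=V$ and $w=W$. Consider the functions $\xi\mapsto\rho(\Psi(p\cdot\xi))$ on $\mathcal{A}_x$, where $\rho$ is a component of some $\nabla^mR$ and $\Psi$ is a composition of flows of fields $H_a$. They are polynomials, and their span is closed under differentiation. They are bounded on the sequence $(0,b_{n_k})$, because $f^{n_k}$ carries the frames $p\cdot(0,b_{n_k})$ into a compact set.

Let $\mathcal{I}$ be the space of translations leaving all these polynomials invariant. It does not depend on $p$, it is preserved by transport along the leaf, and it consists of generators. So $\mathcal{I}\subset\fa_x$. Finitely many of the polynomials, with their derivatives, suffice to define $\mathcal{I}$.

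A sequence on which such a finite family is bounded stays at bounded distance from $\mathcal{I}$. Indeed, by induction on the degree, it stays at bounded distance from the space $\mathcal{I}'$ of translations fixing all the first derivatives. Along $\mathcal{I}'$, each polynomial is affine with a constant linear part, and these linear parts are bounded on the sequence. This proves the first claim.

By Lemma \ref{basic}(a) and (c), $E_x\neq0$ almost everywhere, and hence everywhere by passing to limits.
\end{Pf}

\subsection{Geometry of the leaves}

Let $e\in E$ be a unit vector and $Y\in Q$. Apply $V\wedge e$ to the components $R(W,Y,V,W)$ and $R(W,e,e,Y)$, and use the Bianchi identity. This gives $2S(Y,e)-S(e,Y)=s\la e,Y\ra$ and, for $Y\perp e$, also $S(Y,e)=2S(e,Y)$. Therefore
\begin{equation}
\label{Se}
S(e,\cdot)=S(\cdot,e)=s\la e,\cdot\ra\qquad\mbox{for all }e\in E .
\end{equation}

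Put $J=(V,V\wedge j)$. A \emph{marked leaf} is a leaf with a smooth bounded solution $j$ of (\ref{riccati}), such that $J\in\fa$ at each point and $s$ is constant along $E$. For a parallel section $(\psi v,v\wedge e)$ put $z=\psi j-e$. Then (\ref{riccati}) and (\ref{transport}) give
\begin{equation}
\label{zeq}
z'=\la z,\sigma'\ra j+\psi\left(S(\cdot,\sigma')-S(\sigma',\cdot)\right).
\end{equation}

\begin{lmm}
Almost every leaf is marked by its section $j$.
\end{lmm}

\begin{Pf}
The parameters of a transversal form a countable union of sets $I$ as above. Let $A$ be a regular section of $\fa$, and put $\phi=\la\partial_t,v\ra$. From the definition of $D$, along almost every leaf,
\begin{equation}
\label{dotA}
\mbox{the value of }\dot A\mbox{ is }\phi z\mbox{ modulo }N .
\end{equation}
In particular $\dot A\in\fb$. Consider a point where $A=(0,V\wedge e)$ with $e\neq0$. There $\dot A=(X,B)$, where $X\equiv-\phi e$ modulo $N$. By (\ref{riccati}) and (\ref{zeq}), $B$ induces $-\phi\,e\wedge j$ on $Q$. Hence
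\begin{equation}
\label{bracket}
[\dot A,A]=\phi|e|^2J-\left(\phi\,\eta(e)+\la BV,W\ra\right)A .
\end{equation}
By Lemma \ref{poly} there is such an $A$ at every point, so $J\in\fa$. Since $\dot A$ is a generator and $B$ preserves $N$, the derivative of $s$ along $e$ vanishes.
\end{Pf}

Let $j^E$ be the component of $j$ in $E$, and put $j^\perp=j-j^E$ and $c^2=s-|j^\perp|^2$.

\begin{lmm}
\label{marked}
On a marked leaf, $S$ is symmetric and $|j|^2\leq s$. The bundle $E$ is parallel along $E^\perp$. For sections $Y,Y'$ of $E$, the component of $\nabla_YY'$ in $E^\perp$ is $\la Y,Y'\ra j^\perp$, and the component of $\nabla_Yj^E$ in $E$ is $\eta(Y)j^E-c^2Y$. The function $c$ is constant along $N$ and $E$.
\end{lmm}

\begin{Pf}
Since $J\in\fa$, the vectors $z$ attached to the elements of $\fa$ fill out $E$ at each point. At a zero of $z$, equation (\ref{zeq}) shows that the skew part of $S$ takes values in $E$. It annihilates $E$ by (\ref{Se}), so it is zero. Thus $z'=\la z,\sigma'\ra j$, which gives the claims on the derivatives of sections of $E$.

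Put $q=|j|^2-s$. For $Y\in E$, equations (\ref{riccati}) and (\ref{Se}) give
$$Yq=2\eta(Y)q,\qquad Y\la j,z\ra=\eta(Y)\la j,z\ra+q\la z,Y\ra .$$
The second identity gives the formula for $\nabla_Yj^E$. Together they show that $c^2=|j^E|^2-q$ is constant along $E$. It is constant along $N$, since $j$, $E$ and $s$ are parallel in that direction.

Along an integral curve of $z/|z|$ in the screen, $p=\eta(z/|z|)$ satisfies $p'=q$, and $q'=2pq$. If $q$ were positive, then $\log q$ would be strictly convex and bounded above on $\R$, which is impossible.
\end{Pf}

By passing to limits, at \emph{every} point of $M$ the set $\{e:(V,V\wedge e)\in\fa\}$ is a nonempty affine space parallel to $E$. We extend the definition of $j^\perp$ as its point nearest to the origin. Then $c\geq0$ is defined on all of $M$, and $r=\dim\fa-1$. Both $j^\perp$ and $c$ are continuous on each set where $r$ is constant. Every limit value of $j$ lies in this affine space and has norm at most $\sqrt s$. Hence
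\begin{equation}
\label{continuity}
\mbox{at a point where }c=0,\mbox{ the section }j\mbox{ has the limit }j^\perp .
\end{equation}

On a marked leaf, let $\Phi_t$ be the flow of $-j^E$, regarded as a field in the screen. It preserves $c$ and maps $N$-geodesics to $N$-geodesics. Along a trajectory, normalize $|v(0)|=1$ and $\phi(0)=1$. Let $I_t$ be the derivative of $\Phi_t$ along $N$, measured in units of $v$. By Lemma \ref{marked} and (\ref{riccati}),
\begin{equation}
\label{jacobian}
\det\left(D\Phi_t|_Q\right)=\exp\int_0^t\left(rc^2-|j^E|^2\right),\qquad \phi(t)=\exp\int_0^t|j^E|^2 .
\end{equation}

\begin{lmm}
\label{flow}
Fix $c_0>0$, and consider the part of a marked leaf where $c\geq c_0$. Let $t\geq0$.

(a) The affine averages of $I_t$ over long segments of an $N$-geodesic, issuing from a fixed point, have lower limit at least $C^{-1}e^{-c^2t}$. If the averages of $\tau$ tend to $j$, then those of $I_t$ tend to $\phi(t)$.

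(b) For each $\epsilon>0$, we have $|v(t)|\geq C_\epsilon^{-1}e^{-(c^2+\epsilon)t}$.
\end{lmm}

\begin{Pf}
A trajectory has speed at most $c$, and its unit tangent $u\in E$ satisfies $\nabla_uu=j^\perp$. Let $(\psi,e)$ solve (\ref{transport}) along it, parametrized by arc length. The component $z^\perp$ of $z$ in $E^\perp$ and the component of $e$ in $E\cap u^\perp$ have constant lengths, and $\psi''=c^2\psi+\la z^\perp,j^\perp\ra$. So transport in $\mathcal{A}$ for time $t$, in either direction, has norm at most $Ce^{c^2t}$.

Let $\sigma_1$ be a trajectory. Let $\sigma_2$ be a trajectory of $-j^E$, regarded as a field in $\{V,W_n\}^\perp$, starting on the same $N$-geodesic. Take frames along them in which $v$ and the classes of the $e_i$ are parallel, and in which $w$ is a multiple of $W$ and of $W_n$, respectively. The two frames differ by an element $\xi(t)\in\mathcal{A}$. Its first component $\Delta(t)$ is the affine distance from $\sigma_1(t)$ to $\sigma_2(t)$. The flows of the $H_a$ act affinely, with linear part the transport, so (\ref{omegan}) gives
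$$|D_t\xi|\leq C\left(\frac1{|v|\circ\sigma_1}+\frac1{(\lambda_n|v|)\circ\sigma_2}\right).$$
On a fixed time interval, each of the two terms is comparable to its initial value.

For (a), take $n=0$ and let $\Delta(0)\to\infty$. By (\ref{sublinear}), $D_t\xi=o(\Delta(0))$. The second component of $\xi$ is the integral of $\tau$ along the segment, so $|\xi|\leq C|\Delta|$. Hence the lower limit of $\Delta(t)/\Delta(0)$, which is the average of $I_t$, is at least $C^{-1}e^{-c^2t}$. If the averages of $\tau$ tend to $j$, then $\xi(0)/\Delta(0)\to J$. The first component of the transport of $J$ is $\phi(t)$.

For (b), let both curves start at $x$, so that $\xi(0)=(0,b_n(x))$. Fix $t_0$ and take $n$ large. By Lemma \ref{basic}(a), $D_t\xi=o(|b_n(x)|)$ on $[0,t_0]$, uniformly in $x$. Since $y_n$ is $C$-Lipschitz along $N$-geodesics, at $\sigma_1(t_0)$ we get
$$|b_n|/|v|\leq C|\xi(t_0)|\leq C'e^{c^2t_0}|b_n(x)|,$$
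where $C'$ is independent of $t_0$. Choose $t_0$ with $C'<e^{\epsilon t_0}$, and iterate with this fixed $n$. As $|b_n|$ is bounded above and below on $M$, (b) follows.
\end{Pf}

\begin{propn}
\label{volume}
At almost every point, $r=1$ or $c=0$.
\end{propn}

\begin{Pf}
Let $A=\{r\geq2,\ c\geq c_0\}$, a union of $N$-geodesics invariant under $\Phi_t$. The map $\Phi_t$ is a measurable bijection, and a diffeomorphism of almost every leaf. Its Jacobian for the volume of $M$ is the product of $I_t$ with the two factors in (\ref{jacobian}), namely $e^{rc^2t}I_t$. By Lemma \ref{flow}(a) and the averaging principle,
$$\mathrm{vol}(A)\geq C^{-1}e^{c_0^2t}\,\mathrm{vol}(A)$$
for all $t\geq0$. So $\mathrm{vol}(A)=0$.
\end{Pf}

We record three identities for later use. Work along a set $I$ of parameters on which $j$ is regular. Let $Z(t)\in\fa$ be the element equal to $J$ at $\gamma(t)$, and let $A$ and $A'$ be regular sections of $\fa$. Differentiating $[A,A']=0$ gives
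\begin{equation}
\label{symm}
[\dot A,A']=[\dot A',A].
\end{equation}
By (\ref{dotA}), $\dot Z$ has values in $N$ along the leaf. From the definition of $D$, its endomorphism multiplies $V$ by $\phi(|j|^2-s)$. So
\begin{equation}
\label{dotZ}
\dot Z\in\fa\ \Longleftrightarrow\ |j|^2=s .
\end{equation}
When this holds, $[\dot A,Z]=0$ by (\ref{symm}). Writing $\dot A=(X,B)$, this gives $BV=-\eta(X)V$. Differentiating $\alpha(X)=0$ along $\gamma$ then shows that
\begin{equation}
\label{ddotA}
\mbox{the value }X'\mbox{ of }\ddot A\mbox{ satisfies }\alpha(X')=-2\phi\,\eta(X).
\end{equation}

\section{Classification}

We will use Lie's theorem on the line. A transitive finite-dimensional algebra of germs of vector fields on $\R$ is, in a suitable coordinate, a subalgebra of the projective algebra $\mathfrak{sl}_2$. In particular, none of its nonzero elements vanishes to order three. Note also that an element of $\fa$ which is a Killing field preserving $\F$ induces a field on the local leaf space that vanishes to order two at its leaf.

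\subsection{Horocyclic type}

\begin{thm}
\label{horothm}
If $r=1$ and $c>0$ at some point, then $f$ is of horocyclic type. In this case $e^{\R Z}$ is not precompact modulo $\Gamma$, and $\|D_xf^n\|$ is uniformly comparable to $n^2$.
\end{thm}

\begin{Pf}
Since $r\geq1$ everywhere, the hypothesis holds on an open set, and hence on an open subset of $\Omega$.

\step{1}{on a smaller open set, $N$ is smooth and is preserved by the algebras $\fa$.}

Shrink the open set so that the isotropy algebra of $\fk$ has constant dimension. The isotropy contains a null rotation, so the only nonspacelike line it can fix is $N$. Suppose it fixes $N$ on an open set. There $N$ is a semialgebraic function of the isotropy algebra, so it is preserved by $\fk$ and is smooth on a dense open subset.

Otherwise we use the following theorem (see \cite{DO}). A subalgebra of $\mathfrak{so}(1,d-1)$ fixing no nonspacelike line contains $\mathfrak{so}(E^+)$, for a unique invariant Lorentz subspace $E^+$ of dimension at least three. Here $\dim E^+=3$, because $r=1$. Let $O$ be the invariant open set where this situation holds locally and $c>0$.

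The second fundamental forms of $E^+$ and its complement are $\mathfrak{so}(E^+)$-invariant. So $(E^+)^\perp$ is tangent to a totally geodesic foliation, and $E^+$ to an umbilical foliation with parallel mean curvature. The metric is therefore locally a warped product \cite{PR}. The fibers have constant curvature $-c^2$, and all their Killing fields belong to $\fk$. Each leaf is locally the product of the base with a lightlike geodesic surface in the fiber.

After rescaling, the universal cover $F$ of a fiber in $O$ develops into the anti de Sitter quadric in $\R^{2,2}$. The Killing fields preserving a lightlike geodesic surface are complete along the corresponding leaf of $F$, by Proposition \ref{complete}. So each leaf of $F$ develops bijectively onto a component of the trace of $\mathbf{n}^\perp$, for some lightlike $\mathbf{n}\in\R^{2,2}$. It follows that the leaf space of $F$ is Hausdorff. Indeed, two limits of a sequence of leaves develop onto the same surface. Since the approximating leaves develop injectively, corresponding points of the two limits have no disjoint neighborhoods.

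Let $x$ range over a small open set $O_1$ with compact closure in $O$. Follow a transversal $\gamma_x(t)$, $0\leq t\leq\epsilon$, in the fiber from $x$, on the positive side of the leaf. Let $\mathbf{n}_t$ represent the leaf of $\gamma_x(t)$; it can be chosen Lipschitz in $t$. For $t>0$, write the gradient at $x$ of $\log|\la\mathbf{n}_t,\cdot\ra|$ as $p+qW$ modulo $N$, with $p$ in the screen. This gradient depends only on $x$ and the leaf. We have $|\la\mathbf{n}_t,x\ra|\geq t/C$ and $\mathbf{n}_t=\mathbf{n}_0+O(t)$, so $|p|\leq C$. Moreover, $q=0$ if and only if $\mathbf{n}_t\perp\mathbf{n}_0$.

Suppose $x$ and $f^nx$ are both in $O_1$. In the Hausdorff leaf space, one of the arcs $f^n\gamma_x$ and $\gamma_{f^nx}$ contains the other. If the first is contained in the second, then $|p-qb_n(x)|\leq C$, so $|q|\leq2C/|b_n(x)|$ for all $t$. In the other case, the same holds at $f^nx$, with $-n$ in place of $n$. If the open set where $q\not\equiv0$ were nonempty, then Poincar\'e recurrence would contradict Lemma \ref{basic}(a). So nearby $\mathbf{n}_t$ are mutually orthogonal, and they span a totally isotropic plane. The foliation defined by this plane is smooth, and it is preserved by every null rotation about $N$ and by $\fa$.

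\step{2}{the algebra $\fs\oplus\R Z$.}

Let $\fl$ be the algebra generated by the $\fa(t)$ along a short transversal, and let $\fl_0$ be the ideal of fields tangent to all leaves. Let $A(t)=(0,V\wedge e)$ at $\gamma(t)$. The field $\dot A$ preserves $\F$ and the leaf, hence $j$, so $[\dot A,Z]\in\R Z$. By (\ref{symm}) this bracket equals $[\dot Z,A]$, which vanishes at $\gamma(t)$. So it is zero, and this forces the endomorphism of $\dot Z$ to annihilate $V$. By (\ref{dotZ}), $\dot Z\in\fa$ and $|j^E|=c>0$.

By (\ref{ddotA}), $\ddot A$ is transverse to the leaf. So $A(t)$ induces a field on the leaf space with a zero of order exactly two at $t$. After shrinking the transversal, Lie's theorem gives $\fl/\fl_0\cong\mathfrak{sl}_2$. The fields induced by $Z(t)$ and $\dot Z(t)$ both vanish to order two at $t$, for every $t$, and this forces $Z(t)\in\fl_0$. Then $\dot Z\in\fl_0\cap\fa=\R Z$. So, up to scale, $Z$ is a fixed Killing field spanning $N$, and it is central in $\fl$.

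Since $[\fl_0,\fa]\subset\fl_0\cap\fa=\R Z$, the quotient $\fl/\R Z$ is a central extension of $\mathfrak{sl}_2$. Its generating lines $\fa(t)/\R Z$ are eigenlines of $\dot A$ with nonzero eigenvalue, so it is $\mathfrak{sl}_2$ itself. Thus $\fl=\fs\oplus\R Z$ with $\fs\cong\mathfrak{sl}_2$.

The orbits of $\fl$ are three-dimensional and Lorentzian, with isotropy $\R A$. If $A$ were in $\fs$, then $[\dot A,A]\in\fs\cap\fa=\R A$, contradicting (\ref{bracket}). So $\fs$ acts locally freely, with the same orbits as $\fl$.

\step{3}{$\SL$ acts on $\tM$.}

Let $\Omega_1$ be a component of the subset of $\Omega$ where $r=1$, $c>0$, and the conclusions of steps 1 and 2 hold. It is open. It is saturated, because these conclusions are preserved by transport along leaves. A power of $f$ preserves $\Omega_1$ and the local system $\fs$.

The universal cover of an $\fs$-orbit develops into $\SL$. As in step 1, each of its leaves develops bijectively onto a coset of the connected Borel subgroup, and its leaf space is Hausdorff. So this leaf space is an interval in the universal cover of the projective line.

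Suppose the interval has a right endpoint. The nilpotent line in $\fs$ that fixes the endpoint then defines a line field on the orbit, transverse to $N^\perp$ off a discrete set of leaves. This construction is measurable and equivariant. By Lemma \ref{basic}(d), almost no orbit has a right endpoint, and likewise for left endpoints. So $\fs$ is complete on some orbit.

If a Killing field has a complete orbit through $x$, then it has one through $\exp_xY$ for each $Y\in N^\perp$, because leaves are geodesically complete. Completeness therefore propagates along leaves and along orbits, and $\fs$ is complete on the universal cover of $\Omega_1$.

Suppose $\Omega_1\neq M$, and let $L$ be a boundary leaf reached by a transversal from $\Omega_1$. By transport, the jets of $\fs$ extend to $L$. There they form a copy of $\mathfrak{sl}_2$ in $\fk$ that meets $\fa$ nontrivially. By (\ref{filtration}), this copy is not contained in $\fb$. So some field of $\fs$ is transverse to $L$ somewhere, and its flow leaves $\Omega_1$ in finite time. This contradiction shows that $\Omega_1=M$.

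\step{4}{$e^{\R Z}$ is not precompact modulo $\Gamma$.}

The flow of $Z$ moves a frame by the elements $(t,tj)$ of $\mathcal{A}$. If these frames stay bounded in $M$, then the averages of $\tau$ tend to $j$. By Lemma \ref{flow}(a) and (\ref{jacobian}), the Jacobian of $\Phi_t$ then has averages $e^{2c^2t}$. This is impossible on a compact manifold.

\step{5}{the metric.}

For $x\in\tM$, consider the element of $\fs\cap\fa_x$ with value $Z(x)$. It is nilpotent and depends equivariantly on $x$. This gives an equivariant map from $\tM$ to the plane $\SL/U_0$, where $U_0$ is a unipotent one-parameter subgroup. Thus $\tM=\SL\times_{U_0}M'$. The fiber $M'$ is connected and lies in a leaf, and $U_0$ acts on it by the flow of $Z$.

If $X\in\fs$ is transverse to this leaf, then $\la\cdot,\cdot\ra+\la X,\cdot\ra^2$ is a $Z$-invariant Riemannian metric on $M'$. So the flow of $Z$ on $M'$ is either precompact, or free and proper. In the first case it is precompact on $\tM$, contrary to step 4. Hence $M'=\R\times B$, and $\tM=\SL\times B$ with $Z$ left-invariant.

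The metric is invariant under left translations and under the flow of $Z$. The $\mathrm{ad}\,Z$-invariant linear forms on $\mathfrak{sl}_2$ are the multiples of $\alpha_0$, and the invariant quadratic forms are spanned by $g_0$ and $\alpha_0^2$. This gives (\ref{horo}). The geodesics of $B$ lift to geodesics of leaves, so $B$ is complete.

\step{6}{the isometry $f$.}

Choose $T$ tangent to the $\fs$-orbits. Then $b_n$ lies in the line bundle $E$, which is oriented by $j^E$. For large $n$ it has constant sign, and $b_{-n}$ has the opposite sign. Let $\hat M$ be the affine line bundle of lightlike lines other than $N$ tangent to the orbits. The sections $W_n$ tend uniformly to its two ends, so $\hat M/\la f\ra$ is compact.

The field $Z$ lifts to this compact space, where it is defined up to positive constants. Suppose there is $\ell$ such that its speed changes by a factor outside $[\frac12,2]$ along every piece of orbit of length $\ell$. Then the speed grows exponentially with the length in one direction, and $Z$ is incomplete, which is false. Hence there are $t_k\to\infty$ and lifts $\delta_k$ of powers of $f$ such that $\delta_ke^{t_kZ}$ is bounded.

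Let $\delta\in\Gamma$, and write $\delta_*Z=\chi Z$. Conjugating by $\delta$ shows that $\delta\delta_k\delta^{-1}e^{\chi t_kZ}$ is bounded. The commutator $\delta_k'=\delta_k^{-1}\delta\delta_k\delta^{-1}$ lies in $\Gamma$ and preserves $Z$, so $\delta_k'e^{(\chi-1)t_kZ}$ is bounded. If $\chi\neq1$, then Lemma \ref{hull}, with $\Delta=\Gamma$ and $\fh=\R Z$, gives $Z\in\fp$. This contradicts step 4. So $Z$ descends to $M$, and $f$ preserves it by Lemma \ref{basic}(c).

Take $V=Z$. Then $b_n$ is an additive real cocycle, of constant sign for large $n$. So $|b_n|$ is uniformly comparable to $n$, and $\|Df^n\|$ to $n^2$.

By step 4, $e^{\R Z}$ is closed and noncompact in $\mathrm{Isom}(M)$. Its shear at a point is therefore a proper function of $t$, with opposite signs at the two ends, so it takes all real values. Hence for each $n$ some $f^ne^{-tZ}$ has zero shear at this point. So $e^{\R Z}$ is cocompact in the closed abelian group generated by $f$ and $e^{\R Z}$. That group is then the product of $e^{\R Z}$ and a compact group.
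\end{Pf}

\subsection{The lightlike Killing field}

\emph{From now on, assume that no point has $r=1$ and $c>0$.} By Proposition \ref{volume}, $c=0$ on $\Omega$.

Let $U$ be the open set where $N$ is locally spanned by a Killing field $Z$. The jet of such a field is a multiple of $J$, so $U$ is the set where the line $\R J$ is locally $D$-parallel. On $U$ we have $|j|^2=s$ by (\ref{dotZ}), and the derivatives of $j$ are uniformly bounded. The set $U$ is saturated: $J$ lies in $\fa$, and $\dot Z$ is parallel along leaves. Put $\Sigma=M\setminus U$.

\begin{propn}
\label{portion}
No point $x\in\Sigma$ has a neighborhood in $\Sigma$ on which $c=0$ and the dimensions of $\fk$ and $\fa$ are constant. In particular $\Omega\subset U$.
\end{propn}

\begin{Pf}
Suppose there is such an $x$. Let $\gamma$ be any short transversal near $x$, and put $I=\gamma^{-1}(\Sigma)$. On $I$ the section $j^\perp$ is regular. On the complementary intervals $j$ is uniformly Lipschitz. By (\ref{continuity}), the two fit together to make $j$ Lipschitz along $\gamma$. It suffices to prove that $\dot Z\in\R Z$ almost everywhere on $I$. Then $\R J$ is parallel along all transversals near $x$, which gives the contradiction $x\in U$.

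The derivative of $N$ along $I$ is given by the regular section $j^\perp$. So the derivative of a regular section is again regular, almost everywhere, and identities on subsets of $I$ can be differentiated repeatedly. Let $Z_m$ be the $m$-th derivative of $Z_0=Z$. Suppose that $Z_1\notin\R Z_0$ on a set of positive measure. All that follows holds almost everywhere on this set.

\step{1}{brackets.}

Since $c=0$, we have $\eta|_E=0$ and $|j|^2=s$. So $Z_1\in\fa$ by (\ref{dotZ}), and $Z_2\in\fb$. The endomorphism of $Z_2$ annihilates $V$. By (\ref{symm}) and (\ref{bracket}), $[Z_2,Z_0]=0$ and $[Z_2,Z_1]=qZ_0$ with $q\neq0$. Differentiating,
$$[Z_3,Z_0]=-qZ_0,\qquad[Z_3,Z_1]=qZ_1+\dot qZ_0 .$$

For $Y=(X,B)\in\fk$, put $\chi_Y=\la X,v\ra$, and let $z_Y\in Q$ be the class of $\chi_Yj-Bv$. The pair $(\chi_Y,Bv)$ solves (\ref{transport}), so $z_Y'=\la z_Y,\sigma'\ra j$. We have $Y\in\fb$ if and only if $\chi_Y$ and $z_Y$ vanish at one point. Modulo $N$, the value of $[Y,Z_0]$ is a nonzero multiple of $z_Y$. Hence $z_{Z_3}=0$, and $Z_3\in\fb$ by (\ref{ddotA}). Differentiating again gives $[Z_4,Z_0]\in\fa$, so $z_{Z_4}=0$.

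If $Z_4$ were in $\fb$, then differentiating the formula for $[Z_3,Z_1]$ would give $[Z_3,Z_2]\equiv qZ_2$ modulo $\fa$. Applying $\mathrm{ad}\,Z_3$ to $[Z_2,Z_1]=qZ_0$ would then give $2q^2=-q^2$. So $Z_4\notin\fb$, and every $Y$ with $z_Y=0$ lies in $\fb+\R Z_4$.

\step{2}{$[Z_2,\fk]\subset\fb+\R Z_4$.}

Let $A=(0,V\wedge e)\in\fa$ be nonzero, and let $Y=(X,B)\in\fk$. The bracket formula gives
$$[[Y,A],A]\equiv-|e|^2\left(\alpha(X)V,\ V\wedge BV\right)\quad\mbox{modulo }A .$$
The left side is in $\fa$, so $z_Y\in E$. Let $z\in E$ be the vector attached to $Z_1$. Both $z$ and $z_Y$ are orthogonal to $j$, so $\la z,z_Y\ra$ is constant on the plaque. By (\ref{dotA}), $\chi_{[Z_2,Y]}=\phi\la z,z_Y\ra$ is a constant multiple of $\phi$. By (\ref{riccati}), this means that $z_{[Z_2,Y]}=0$.

\step{3}{the Killing form.}

Let $\kappa$ be the Killing form of $\fk$. By (\ref{filtration}), $\kappa(\fa,\fb)=0$, so $\kappa(Z_1,Z_2)=\kappa(Z_1,Z_3)=0$. Differentiating gives in turn $\kappa(Z_2,Z_2)=0$, $\kappa(Z_2,Z_3)=0$ and $\kappa(Z_1,Z_4)=0$. By step 2,
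$$q\,\kappa(Z_0,Y)=-\kappa(Z_1,[Z_2,Y])=0\qquad\mbox{for all }Y\in\fk .$$
Differentiating, all the $Z_m$ lie in the kernel of $\kappa$, which is a solvable ideal. Hence $Z_0=q^{-1}[Z_2,Z_1]$ lies in the nilradical. So $\mathrm{tr}(\mathrm{ad}\,Z_0\circ\Pi)=0$ for every product $\Pi$ of operators in $\mathrm{ad}\,\fk$. Differentiating three times gives the same for $Z_3$, so $\mathrm{ad}\,Z_3$ is nilpotent. But it has the eigenvalue $-q\neq0$.
\end{Pf}

Shrink $\Omega$ so that the algebra of germs in $\fk$ tangent to all leaves has locally constant dimension. The new $\Omega$ is still dense, open, saturated and invariant.

\begin{propn}
\label{nil}
Statement (d) of Theorem \ref{main} holds for $\Omega$, and statement (b) holds for $x\in\Omega$. The orbit under $Z$ of a frame over $\Omega$ is precompact and lies over a compact subset of a leaf.
\end{propn}

\begin{Pf}
Let $\Omega_1$ be a component of $\Omega$, with fundamental group $\Gamma_1$. Replace $f$ by a power preserving it.

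\step{1}{the Heisenberg algebra.}

Each $\fa$ commutes with $Z$, so it preserves $\F$. By (\ref{ddotA}), its elements induce fields on the leaf space vanishing to order three. By Lie's theorem and the choice of $\Omega$, these fields are zero. So each $\fa$ is an abelian ideal in the algebra of Killing fields in $\fk$ that preserve every leaf. The sum $\fh$ of these ideals, over the leaves of $\widetilde\Omega_1$, is therefore nilpotent, and $Z$ is central in it.

By (\ref{bracket}), $A\mapsto[\dot A,A]$ is a definite quadratic form on $\fa/\R Z$ with values in $\R Z$. The algebra $\fh$ preserves this form and acts nilpotently, so it acts trivially on $\fa/\R Z$. Thus $[\fh,\fh]=\R Z$, and $\fh$ is the sum of a Heisenberg algebra and an abelian one. Its fields are complete by Proposition \ref{complete}. This proves (d).

\step{2}{the nilpotent hull.}

Let $G$ be the group of isometries of $\widetilde\Omega_1$ preserving $N$ and $\fh$. Let $\Delta$ be the discrete subgroup of lifts of the powers of $f$, and let $P$ be given by Lemma \ref{hull}.

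For almost every $x$, Lemmas \ref{basic}(c) and \ref{poly} provide $\delta_k\in\Delta$, and $X_k\to\infty$ in $\fa_x$ vanishing at $x$, such that $\delta_ke^{X_k}$ carries a frame at $x$ into a compact set. So $\fp+\R Z$ contains a nonzero element $A_x\in\fa_x$ vanishing at $x$. By passing to limits, this holds for every $x$.

Along a transversal, choose $t_k\to t_0$ with $A_{t_k}\to A_{t_0}\neq0$. Then
$$[A_{t_k},A_{t_0}]=(t_k-t_0)\left([\dot A,A]+o(1)\right),$$
where $A$ is a section of $\fa$ through $A_{t_0}$. This is a nonzero multiple of $Z$. Hence $Z\in[\fp,\fp]$, and $A_x\in\fp$ for every $x$.

The commutator subgroup of the lattice $\Delta\cap P$ is cocompact in $[P,P]$ and is contained in $\Gamma_1$. Moreover, $[P,P]$ preserves each leaf, because a nilpotent algebra of vector fields on a line is abelian. This proves the last assertion.

\step{3}{nilmanifolds.}

Replace $P$ by its universal cover, and let $\Lambda$ be the preimage of the lattice. The homomorphism $\Lambda\to\Z$, sending a lift of $f^n$ to $n$, extends to $P\to\R$. Let $P_0$ be the kernel of the extension. The lattice $\Lambda_0=\Lambda\cap P_0$ of $P_0$ acts by deck transformations, so the isotropy of $P_0$ has bounded derivatives. Hence $A_x\notin\fp_0$, and $P=P_0\,e^{\R A_x}$.

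Choose $\delta\in\Lambda$ covering $f^m$ with $m\geq1$, and write $\delta=p_1e^{tA_x}$ with $p_1\in P_0$. Then $\delta(px)=(\delta p\delta^{-1})p_1x$ for $p\in P_0$. Take $X=\Lambda_0\backslash P_0$, with $\pi(p)=px$ and the unipotent affine map $p\mapsto(\delta p\delta^{-1})p_1$.
\end{Pf}

Let $U_0$ be a component of $U$, with fundamental group $\Gamma_0$. Let $\mathcal{R}$ be the closure of $\Gamma_0\,e^{\R Z}$ in $\mathrm{Isom}(\widetilde U_0)$. By Proposition \ref{nil} and properness on the frame bundle, $\Gamma_0$ is cocompact in $\mathcal{R}$. Hence $\Gamma_0\cap\mathcal{R}^0$ is cocompact in the identity component $\mathcal{R}^0$. The same proposition shows that the Killing fields of $\mathcal{R}^0$ are tangent to the leaves on a dense set, and hence everywhere.

\begin{propn}
\label{global}
We have $U=M$.
\end{propn}

\begin{Pf}
Suppose $\Sigma\neq\emptyset$. It is nowhere dense, so the \emph{boundary leaves}, those reached by a transversal from $U$, are dense in it. On a nonempty relatively open subset of $\Sigma$, the dimensions of $\fk$ and $\fa$ are constant, and $c$ is continuous there. By Proposition \ref{portion}, it is enough to show that $c=0$ on each boundary leaf $L$.

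Let $L$ be reached from the component $U_0$. The jets of $Z$ and of the Killing fields of $\mathcal{R}^0$ extend to $L$ by transport. We obtain a solution $j$ of (\ref{riccati}) on $L$ with $J\in\fa$ and $|j|^2=s$. By (\ref{Se}), $s$ is constant along $E$, so $L$ is marked and $|j^E|=c$. The fields of $\mathcal{R}^0$ are tangent to $L$ and complete on it. So the $Z$-orbits of the frames over a compact subset of $L$ remain in a compact set of frames over $L$. In particular, the averages of $\tau$ tend to $j$.

Suppose $c>0$ somewhere on $L$. Then $r\geq2$ on $L$, by the standing assumption. Choose a compact union of $N$-geodesics $A\subset L$, with nonempty interior, on which $c\geq c_0>0$.

For $y\in L$, let $\rho(y)$ be the length of the longest segment of the integral curve of $\pm T$ from $y$ that lies in $U_0$, truncated at a small $\epsilon_0$. These segments are disjoint, so $\rho$ is integrable on $L$ for the volume $\mathrm{vol}_L$ defined by $|\cdot|$.

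Along a trajectory of $\Phi_t$, the linear holonomy multiplies transverse lengths by $\phi/|v|$. On leaves of $U_0$ within distance $\epsilon_0$, the logarithmic rate differs from this one by $O(\epsilon_0)$, because $\theta-\eta$ has uniformly bounded derivatives on $U_0$. Given $\epsilon>0$, we can therefore choose $\epsilon_0$ so that, for trajectories starting in $A$,
$$\rho(t)\geq C^{-1}e^{-\epsilon t}\min_{t'\leq t}\frac{\phi(t)\,|v(t')|}{\phi(t')\,|v(t)|}.$$
Since $\phi$ increases, Lemma \ref{flow}(b) gives $\rho(t)|v(t)|\geq C^{-1}e^{-(c^2+2\epsilon)t}$.

By (\ref{jacobian}), the Jacobian of $\Phi_t$ for $\mathrm{vol}_L$ is $e^{(r-1)c^2t}I_t|v(t)|$. By Lemma \ref{flow}(a), the affine averages of $I_t$ tend to $e^{c^2t}$. The flow of $V$ preserves $\mathrm{vol}_L$, and on $A$ its parameter is uniformly comparable to the affine one. Birkhoff's theorem now gives
$$\int_{\Phi_tA}\rho\ d\mathrm{vol}_L\geq C^{-1}\int_Ae^{((r-1)c^2-2\epsilon)t}\,d\mathrm{vol}_L .$$
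For $2\epsilon<c_0^2$ the right side is unbounded, a contradiction.
\end{Pf}

\subsection{Nil type}

We now have a Killing field $Z$ spanning $N$ on $\tM$, so $N$ and $\F$ are smooth. The group $\mathcal{R}$ contains $\Gamma$ cocompactly, which is statement (a) of Theorem \ref{main}. In particular, $\mathcal{R}$ acts properly on $\tM$.

\begin{thm}
\label{nilthm}
The isometry $f$ is of nil type, and $\|D_xf^n\|$ is uniformly comparable to $n^2$.
\end{thm}

\begin{Pf}
It remains to prove the growth estimate, statement (c), and statement (b) for $x\notin\Omega$.

\step{1}{an invariant section of $N$.}

Let $\mathfrak{r}$ be the Lie algebra of $\mathcal{R}^0$. The Haar measure for which $\Gamma\cap\mathcal{R}^0$ has covolume one is invariant under $\Gamma$ and the lifts of $f$. At $x\in\tM$, send an element of $\mathfrak{r}$ to the class of its value in $Q_x$, together with the endomorphism it induces on $Q_x$. The kernel of this map is $\R Z$. Indeed, any other element of the kernel would yield noncompact isotropy, contrary to properness.

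So $\mathfrak{r}/\R Z$ has a Euclidean norm depending smoothly and equivariantly on $x$. Dividing the Haar measure by the corresponding volume gives a norm on $N_x$. Its future unit vector is a smooth section $V$ of $N$, invariant under $f$ and $\mathcal{R}$.

Use this $V$, and choose $T$ to be $\mathcal{R}$-invariant, which is possible by properness. Then $\lambda_n=1$. Also $[Z,W]=0$, which gives $\tau=j$.

\step{2}{quadratic growth.}

Since $(f^n)^*j=j$, the terms $\frac12|b_n|^2j$ cancel between (\ref{db}) and (\ref{omegan}). For unit $Y\in N^\perp$ we get
$$\nabla_Wb_n=-\eta(b_n)b_n+O(|b_n|),\qquad \nabla_Yb_n+\theta(Y)b_n=\la Y,b_n\ra j+O(1).$$
So the unit sections $b_n/|b_n|$ are uniformly Lipschitz. Let $e$ be the uniform limit of a subsequence, with $n\to+\infty$. It is $f$-invariant by (\ref{cocycle}). Then $\la b_n,e\ra$ is an additive real cocycle, and for some $n$ it is at least $1$ everywhere. Hence $C^{-1}n\leq|b_n|\leq Cn$ for all large $n$. As $\|Df^n\|$ is comparable to $1+|b_n|^2$, the growth is quadratic.

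\step{3}{the affine structure.}

By Lemma \ref{poly}, every such limit $e$ lies in $E$. So $\eta(e)=0$ on $\Omega$, and hence everywhere. The second equation of step 2 shows that $d\log|b_n|+\theta$ tends uniformly to zero along leaves.

By Birkhoff's theorem on the orthonormal frame bundle of $Q$, the sequence $|b_n|/n$ converges almost everywhere to an invariant function $\beta$. It is bounded above and below, and $d\log\beta=-\theta$ along almost every leaf. Along leaves we also have $d\log|Z|=-\theta-\eta$, since the jet of $Z$ is a multiple of $J$. As $d\alpha=(\theta-\eta)\wedge\alpha$, the locally bounded form $\beta^2\alpha/|Z|$ on $\tM$ is closed in the sense of distributions.

Let $u$ be a primitive. It is constant on leaves and locally bi-Lipschitz on transversals. The lifts of the powers of $f$ multiply $|Z|$ by constants, so they act affinely on $u$. This is (c).

\step{4}{an orbit outside $\Omega$ meets finitely many plaques of each chart.}

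Suppose instead that points $x_k$ of such an orbit lie on distinct plaques and converge to $y$. Lift them near a lift of $y$, and let $\delta_k$ be a lift of a power of $f$ with $\delta_kx_k=x_{k+1}$. The affine maps induced by the $\delta_k$ are nontrivial and tend to the identity. Let $\gamma$ be a short transversal through $y$. Let $K\subset\R$ be the set of values of $u$ at the points of $\gamma$ outside $\Omega$.

We claim that these affine maps preserve $K$ near $u(y)$, on an interval independent of $k$. Let $\gamma_k$ be a short transversal through $x_k$. The curve $\delta_k\gamma_k$ may be long, but $|Z|$ is uniformly bounded above and below on it, because $V$ is invariant. So at each of its points, the transversal of a fixed small length covers a fixed interval of values of $u$ around $u(y)$. The leaf of this transversal with a given value of $u$ depends in a locally constant way on the point of the curve. Thus $\delta_k$ maps the leaves meeting $\gamma$ near $y$ to leaves meeting $\gamma$. The same holds for $\delta_k^{-1}$, and the claim follows.

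Suitable powers of the affine maps converge to a nontrivial local one-parameter group, which preserves $K$ near $u(y)$. This group has at most one fixed point, and $K$ accumulates at $u(y)$. So $K$ has interior, which contradicts the density of $\Omega$.

\step{5}{nilmanifolds outside $\Omega$.}

Let $x\notin\Omega$. By step 4, after replacing $f$ by a power, the orbit of $x$ lies in a compact subset of its leaf $L$. Let $G$ be the Lie group of affine transformations of $\widetilde L$ that preserve $N$, the metric of $Q$, and $\fa$. It acts properly on the bundle of linear frames of $\widetilde L$.

The values of the elements of $\fa$ are complete affine vector fields on $\widetilde L$, and they form an abelian ideal of the Lie algebra of $G$. The lifts of the powers of $f|_L$ form a discrete subgroup, because $|b_n|\to\infty$. Apply Lemma \ref{hull} with $\fh=\fa$. By Lemma \ref{poly}, the algebra $\fp$ contains a nonzero element of $\fa$ vanishing at $x$. Step 3 of Proposition \ref{nil} now applies without change and gives (b).
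\end{Pf}

\begin{Pf} of Theorems \ref{main} and \ref{growth}

If some point has $r=1$ and $c>0$, apply Theorem \ref{horothm}. Otherwise apply Theorem \ref{nilthm}. The two types exclude each other, since $e^{\R Z}$ is precompact modulo $\Gamma$ only in the second.

For Theorem \ref{growth}, passing to a finite cover or to a power does not affect the growth. An equicontinuous isometry has bounded derivatives. An isometry of positive entropy has a positive Lyapunov exponent for some invariant measure, by Ruelle's inequality. Every other isometry has quadratic growth, by Theorems \ref{horothm} and \ref{nilthm}.
\end{Pf}

\end{document}
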